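\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\h}{\mathbf h}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\title[The Julia set of a random H\'enon map]{The Julia set of a random H\'enon map is the support of its equilibrium measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A bounded sequence of H\'enon maps of $\C^2$ has a Julia set $J$ and an equilibrium measure $\mu$ supported in $J$. For a single map, the equality $\supp\mu=J$ is the question known as $J=J^*$. We prove that equality holds almost surely when independent absolutely continuous noise, however small, is added to an arbitrary H\'enon map or skew product of H\'enon maps. No hyperbolicity and no condition on the Jacobian is assumed. Equality also holds on almost every fiber of a generic skew product over an aperiodic base, and for dissipative sequences it can fail only in infinite codimension. For uniform noise we also show that the forward Julia set has zero volume and that the Fatou components with bounded orbits are finitely many attracting basins.
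\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Friedland and Milnor \cite{FM}, every polynomial automorphism of $\C^2$ with non-trivial dynamics is conjugate to a finite composition of maps
\begin{equation}\label{henon}
h(x,y)=(y,\;p(y)-ax),\qquad \deg p\ge 2,\quad a\ne0 .
\end{equation}
We call such a composition a H\'enon map. It has two natural Julia sets. The first is the set $J$ where neither the forward nor the backward iterates are normal. The second is the support $J^*\subset J$ of the equilibrium measure, which is also the closure of the saddle periodic points \cite{BS3}.

In one variable the corresponding sets agree. Whether $J=J^*$ has been one of the main questions on H\'enon maps since the work of Bedford and Smillie; see \cite{GP}, and \cite{BH} for a recent statement. Equality is known for maps that are hyperbolic on $J$ \cite{BS1} or on $J^*$ \cite{F,GP,D}. It is also known for certain semi-parabolic maps \cite{RT}, and for substantially dissipative maps that are quasi-hyperbolic or have a dominated splitting \cite{LP,GP}. Each of these results starts from some form of hyperbolicity. In this paper we answer the question for random H\'enon maps and for generic families, with no such hypothesis.

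\medskip

A sequence $\h=(h_n)_{n\in\Z}$ of maps $h_n(x,y)=(y,p_n(y)-a_nx)$ of the form \eqref{henon} is \emph{bounded} if the degrees $d_n=\deg p_n$ and all the coefficients are bounded, and the $a_n$ and the leading coefficients of the $p_n$ are bounded away from zero. The orbit of $z\in\C^2$ is defined by $z_0=z$ and $z_{n+1}=h_n(z_n)$ for $n\in\Z$. Let $K^\pm_\h$ be the set of $z$ for which $z_n$ stays bounded as $n\to\pm\infty$, and put
\[
K_\h=K^+_\h\cap K^-_\h,\qquad J^\pm_\h=\pa K^\pm_\h,\qquad J_\h=J_\h^+\cap J_\h^- .
\]
The Green functions, the Green currents and the equilibrium measure are
\[
G^+_\h(z)=\lim_{n\to\infty}\frac{\log^+\|z_n\|}{d_0\cdots d_{n-1}},\qquad
G^-_\h(z)=\lim_{n\to\infty}\frac{\log^+\|z_{-n}\|}{d_{-1}\cdots d_{-n}},
\]
\[
\mu^\pm_\h=\frac1{2\pi}dd^cG^\pm_\h,\qquad \mu_\h=\mu^+_\h\wedge\mu^-_\h .
\]

Bounded sequences arise from skew products
\begin{equation}\label{skew}
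H(\la,z)=(\si(\la),H_\la(z)),\qquad H_\la=H^{(m)}_\la\circ\cdots\circ H^{(1)}_\la .
\end{equation}
Here $\si$ is a homeomorphism of a compact metric space $M$, and each $H_\la^{(j)}(x,y)=(y,p_{j,\la}(y)-a_j(\la)x)$ is a map of the form \eqref{henon} of fixed degree, depending continuously on $\la$. The fiber over $\la$ carries the sequence $\h(\la)$ given by $h_{mn+j-1}=H^{(j)}_{\si^n(\la)}$.

The pluripotential theory of these families, and of random sequences of H\'enon maps, is due to Pal and Verma \cite{P,PV}. In particular, $\mu_{\h(\la)}$ is the equilibrium measure of $K_{\h(\la)}$, and
\[
\supp\mu^\pm_{\h(\la)}=J^\pm_{\h(\la)},\qquad \supp\mu_{\h(\la)}\subset J_{\h(\la)};
\]
see \cite[Chapters 1 and 5]{P}, where the measure is written $\vartheta_\la$. Green functions for more general random products have been constructed by Nerri\`ere \cite{N}. We are concerned with the reverse of the last inclusion.

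\medskip

For a bounded sequence $c=(c_n)$ of complex numbers, let $\h+c$ be the sequence obtained by replacing $p_n$ with $p_n+c_n$. An \emph{absolutely continuous noise} for $H$ is a Borel family $(\pi_\la)_{\la\in M}$ of probability measures on a fixed bounded subset of $\C^m$, each absolutely continuous with respect to Lebesgue measure. Given $\la$, we draw the blocks $(c_{mn},\dots,c_{mn+m-1})$, $n\in\Z$, independently with laws $\pi_{\si^n(\la)}$. Throughout, $\vartheta$ is a $\si$-invariant probability measure on $M$.

\begin{thm}\label{main}
Let $H$ be any skew product of the form \eqref{skew}, with any absolutely continuous noise. Then for $\vartheta$-almost every $\la$, almost surely,
\[
\supp\mu_{\h(\la)+c}=J_{\h(\la)+c}.
\]
If every $H_\la$ preserves volume, this set is all of $K_{\h(\la)+c}$, and it has zero volume.
\end{thm}

When $M$ is a point, the theorem says that $J=J^*$ holds almost surely for arbitrarily small random perturbations of \emph{every} H\'enon map. It also applies to independent H\'enon maps with a common law that is compactly supported and absolutely continuous in the coefficients. For this, take for $M$ the space of sequences of non-constant coefficients, and for $\pi_\la$ the conditional law of the constant terms. Since $\mu$ gives no mass to pluripolar sets, it follows that $J$ is almost surely perfect, and non-pluripolar near each of its points.

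\medskip

Theorem \ref{main} comes from a deterministic statement in which only finitely many maps are perturbed. We say that $K^\pm_\h$ is \emph{thin}, with exponent $\eta>0$, if for every bounded set $B$,
\[
\vol\{z\in B: G^\pm_\h(z)\le t\}=O(t^\eta)\qquad\text{as }t\to0 .
\]
For instance, $K^-_\h$ is thin when $\h$ is dissipative, in the sense that $\limsup_{n\to\infty} \frac1n\log|a_{-1}\cdots a_{-n}|<0$. We write $\D_\rho$ for the open disc of radius $\rho$ about $0$, and extend finite sequences $c$ by zero.

\begin{thm}\label{finite}
Let $\h$ be a bounded sequence for which $K^+_\h$ or $K^-_\h$ is thin with exponent $\eta$, and let $\rho,A>0$. There is a finite interval $I\subset\Z$ such that
\[
\{c\in\D_\rho^I:\ \supp\mu_{\h+c}\ne J_{\h+c}\}
\]
has Hausdorff codimension at least $A$ in $\C^I$. One can take $I=\{0,\dots,N-1\}$ in the first case and $I=\{-N,\dots,-1\}$ in the second, where $N$ depends only on $\eta$, $\rho$, $A$ and the bounds for $\h$.
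\end{thm}

We next describe the complement of the Julia sets. A single H\'enon map can have infinitely many sinks \cite{Bu} or a wandering Fatou component \cite{BB}. Noise removes these phenomena. By \emph{uniform noise} of size $\rho$ we mean that the $c_n$ are independent and uniformly distributed in $\D_\rho$.

\begin{thm}\label{fatou}
Let $H$ be any skew product of the form \eqref{skew}, with uniform noise of any size $\rho>0$. For $\vartheta$-almost every $\la$, the sequence $\h(\la)+c$ almost surely has the following properties.
\begin{itemize}
\item[$(i)$] $J^+$ has zero volume.
\item[$(ii)$] $\Int K^+$ has finitely many components.
\item[$(iii)$] If $\Omega$ is such a component and $z\in\Omega$, then $\Omega=\{z':\|z'_n-z_n\|\to0 \text{ as } n\to+\infty\}$. The convergence is exponentially fast on compact subsets of $\Omega$.
\end{itemize}
The same holds for $J^-$ and $K^-$ in backward time.
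\end{thm}

Results of this type go back to Forn{\ae}ss--Sibony \cite{FS} and Forn{\ae}ss--Weickert \cite{FW} for endomorphisms. Sumi \cite{S} obtained them for an open dense set of laws of independent H\'enon maps. Theorem \ref{fatou} allows any base and has no genericity assumption. Together with Theorem \ref{main}, it lets us return to skew products without noise. For $b\in C(M,\C^m)$, let $H^b$ be obtained from $H$ by replacing $p_{j,\la}$ with $p_{j,\la}+b_j(\la)$, and let $\h^b(\la)$ be its fiber sequences.

\begin{thm}\label{generic}
Assume that $\vartheta$ gives no mass to the periodic points of $\si$. There is a residual set of $b\in C(M,\C^m)$ for which $\supp\mu_{\h^b(\la)}=J_{\h^b(\la)}$ for $\vartheta$-almost every $\la$.
\end{thm}

Periodic sequences form a null set, so these theorems do not decide whether $J=J^*$ for an individual H\'enon map. They do give the following asymptotic statement.

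\begin{cor}\label{long}
Let $h$ be of the form \eqref{henon}, let $h_c=h+(0,c)$, and let $c_0,\dots,c_{n-1}$ be independent and uniform in $\D_\rho$. The Hausdorff distance between the sets $J$ and $J^*$ of the H\'enon map $h_{c_{n-1}}\circ\cdots\circ h_{c_0}$ tends to zero in probability as $n\to\infty$.
\end{cor}

The difficulty in Theorems \ref{main} and \ref{finite} is that they concern \emph{all} points of $J$, including those with no stable or unstable manifold. We avoid invariant manifolds altogether. Suppose $K^+$ is thin and $\mu$ vanishes on a ball around a point of $J$. Then $G^+$ is harmonic along the current $\mu^-$. Sweeping along this current from an $\ep$-ball gives a diffuse measure, determined by the past alone, on which $G^+$ is at most a power of $\ep$ on average. Only $O(\ep^{-4})$ such measures are needed. On the other hand, finitely many future constants $c_n$ move any $k$ distinct points independently, so $G^+$ is this small at all $k$ of them with probability $O(\ep^{\gamma k})$, where $\gamma>0$ does not depend on $k$. It remains to take $k$ large.

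\medskip

Section 2 collects preliminaries. Sections 3 and 4 contain the sweeping construction and the estimate for $k$ points. Theorems \ref{finite} and \ref{main} are proved in Section 5, Theorem \ref{fatou} in Section 6, and Theorem \ref{generic} and Corollary \ref{long} in Section 7.

\section{Some preliminaries}

\subsection{Filtration and Green functions}
Let $\h$ be a bounded sequence with $d_n\le\Delta$, and let $S$ be the shift, $(S\h)_n=h_{n+1}$. Put
\[
V=\{|x|,|y|\le R\},\quad V^+=\{|y|>R,\ |y|\ge|x|\},\quad V^-=\{|x|>R,\ |x|>|y|\}.
\]
Take $R$ large in terms of the bounds for $\h$. Then each $h_n$ maps $V^+$ into itself and at least doubles $|y|$ there, and each $h_n^{-1}$ maps $V^-$ into itself and at least doubles $|x|$ there. Hence $K_\h\subset V$, the set $V\cup V^+$ is forward invariant, and every bounded set enters it after finitely many steps. We also take $R$ so large that $G^+_{S^n\h}\ge1$ on $V^+$ for all $n$. When $\h$ is perturbed, one $R$ is chosen for all the perturbations.

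We use the following facts from \cite[Chapters 3--5]{P}. They are stated there for monic polynomials and periodic degrees, but the proofs depend only on the filtration. The limits defining $G^\pm_\h$ are locally uniform in $z$, and uniform over sequences with common bounds. The functions $G^\pm_\h$ are continuous and plurisubharmonic, vanish exactly on $K^\pm_\h$, and are pluriharmonic elsewhere. Further,
\[
G^+_{S\h}\circ h_0=d_0\,G^+_\h,\qquad \supp\mu^\pm_\h=J^\pm_\h,\qquad \supp\mu_\h\subset J_\h .
\]
On sequences with common bounds, $G^\pm_\h$ and $\mu_\h$ depend continuously on $\h$ for the product topology. Note that $G^+_\h$ depends only on $(h_n)_{n\ge0}$, and $G^-_\h$ only on $(h_n)_{n<0}$.

Time can be reversed. If $\iota(x,y)=(y,x)$ and $h$ is given by \eqref{henon}, then
\begin{equation}\label{reverse}
\iota\circ h^{-1}\circ\iota\,(x,y)=(y,\;a^{-1}p(y)-a^{-1}x).
\end{equation}
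So $(\iota\, h_{-1-n}^{-1}\,\iota)_n$ is again a bounded sequence, with the signs $\pm$ exchanged. A perturbation by $c_n$ becomes a perturbation by $c_n/a_n$.

\subsection{A lemma on small values of the Green function}

\begin{lem}\label{basic}
Let $\h$ be a bounded sequence.
\begin{itemize}
\item[$(i)$] There is $\alpha\in(0,1]$, depending only on the bounds for $\h$, such that for every bounded set $B$,
\[
G^+_\h(z')\le C\big(G^+_\h(z)+\|z-z'\|\big)^\alpha,\qquad z,z'\in B .
\]
The constant $C$ depends only on $B$ and on those bounds.
\item[$(ii)$] Let $E_{\ell,n}$ be the set of positions $z_\ell$ of the orbits with $z_j\in V$ for $\ell\le j\le n$. Suppose there is $\gamma>0$ such that, for infinitely many $\ell\ge0$, we have $\vol E_{\ell,n}=O(e^{-\gamma n})$ as $n\to\infty$. Then $K^+_\h$ is thin with exponent $\gamma/\log\Delta$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $\ell$ so that $z_j\notin V^-$ for $z\in B$ and $j\ge\ell$. Since $G^+_{S^j\h}(z_j)\le\Delta^jG^+_\h(z)$, and $G^+_{S^j\h}\ge1$ on $V^+$,
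\begin{equation}\label{stay}
z\in B,\quad G^+_\h(z)<\Delta^{-n}\quad\Longrightarrow\quad z_j\in V\ \text{ for }\ell\le j\le n .
\end{equation}
This gives $(ii)$, because $z\mapsto z_\ell$ has constant Jacobian.

For $(i)$, let $\Lambda\ge\Delta$ be a Lipschitz constant for all the $h_n$ on the $1$-neighborhood of $V$. Put $s=G^+_\h(z)+\|z-z'\|$, which we may assume positive and small. We have $\|z_\ell-z'_\ell\|\le C_1s$ with $C_1\ge1$. Let $n\ge\ell$ be the largest integer with $C_1\Lambda^ns<1$. By \eqref{stay} and induction, $z_j\in V$ and $\|z_j-z_j'\|<1$ for $\ell\le j\le n$. Hence $G^+_\h(z')\le 2^{-n}G^+_{S^n\h}(z'_n)\le C2^{-n}$. This proves $(i)$ with $\alpha=\log2/\log\Lambda$.
\end{proof}

Thinness of $K^+_\h$, and its exponent, are unchanged if $\h$ is shifted or if finitely many of its terms are modified. We always have $\vol E_{\ell,n}\le|a_\ell\cdots a_{n-1}|^{-2}\vol V$. After reversing time, this shows that $K^-_\h$ is thin for a dissipative sequence.

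\section{Sweeping along a positive closed current}

In this section we construct a substitute for harmonic measure on the leaves of a current. No laminar structure is required. The construction is classical balayage, in the spirit of the relation between Jensen measures and positive currents in \cite{DS}.

\begin{prop}\label{sweep}
Let $T$ be a positive closed $(1,1)$-current on $\C^2$ and let $U=B(\zeta,r)$ be a ball. Let $B\subset B(\zeta,r/2)$ be an open ball that meets $\supp T$. There is a probability measure $\nu$ on $\pa U$ such that
\begin{itemize}
\item[$(i)$] $\nu(B(w,\de))\le\log4/\log(2r/\de)$ for all $w\in\pa U$ and $0<\de<r/2$;
\item[$(ii)$] $\int u\,d\nu\le\sup_Bu$ for every continuous plurisubharmonic function $u$ on $\C^2$ with $dd^cu\wedge T=0$ on $U$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\beta=dd^c\|z\|^2$ and $\psi=r^2-\|z-\zeta\|^2$. Choose $\chi\in C_0^\infty(B)$ with $0\le\chi\le1$ and $\kappa:=\int\chi\,\beta\wedge T>0$. Let $T_j$ be the sum of $\beta/j$ and a regularization of $T$ by convolution, so that the $T_j$ are K\"ahler forms converging to $T$.

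The operator $L_jg=(dd^cg\wedge T_j)/(\beta\wedge T_j)$ is elliptic, with smooth coefficients and no term of order zero. Let $g_j\in C^\infty(\overline U)$ solve
\[
L_jg_j=-\chi\ \text{ in }U,\qquad g_j=0\ \text{ on }\pa U .
\]
As $L_j\psi=-1$, the maximum principle gives $0\le g_j\le\psi$. In particular $\nu_j=-d^cg_j\wedge T_j|_{\pa U}$ is a positive measure. Since $T_j$ is closed, Stokes' theorem gives
\[
\int_{\pa U}u\,d\nu_j=\int u\chi\,\beta\wedge T_j+\int_Ug_j\,dd^cu\wedge T_j
\]
for smooth $u$. By regularization this also holds for continuous plurisubharmonic $u$. Taking $u=1$ shows that the mass of $\nu_j$ tends to $\kappa$. Let $\nu$ be a weak limit point of $\nu_j/\kappa$.

For continuous plurisubharmonic $u$, the measures $dd^cu\wedge T_j$ converge weakly to $dd^cu\wedge T$. The function $\max(\psi,0)$ is continuous with compact support. Hence
\begin{equation}\label{green}
0\le\int u\,d\nu-\frac1\kappa\int u\chi\,\beta\wedge T\le\frac1\kappa\int_U\psi\,dd^cu\wedge T .
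\end{equation}
The right inequality gives $(ii)$.

Apply the left inequality to $u=\log\max(\|z-w\|,\de)$. This function is at least $\log(r/2)$ on $B$ and at most $\log(2r)$ on $\pa U$. So
\[
\log(r/2)\le\log(2r)-\nu(B(w,\de))\log(2r/\de),
\]
which is $(i)$.
\end{proof}

We have no lower bound for the mass $\kappa$, and it is essential that neither $(i)$ nor $(ii)$ involves it.

\section{The motion of finitely many points}

Fix a bounded sequence $\h$ and an integer $k\ge1$. For a tuple $\mathbf z=(z^1,\dots,z^k)$ of distinct points of $\C^2$, let
\[
\Phi^N_{\mathbf z}:\C^N\to\C^{2k},\qquad (c_0,\dots,c_{N-1})\mapsto(z^1_N,\dots,z^k_N),
\]
where the orbits are those of $\h+c$. This is a polynomial map whose degree is bounded in terms of $N$ and $\Delta$. The aim of this section is the following estimate. The exponent on its right side does not depend on $k$.

\begin{prop}\label{kpoint}
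There is $N=N(k,\Delta)$ with the following property. For every $\rho>0$ and every compact set $Z$ of $k$-tuples of distinct points, there is a constant $C$ such that
\[
\vol\{c\in\D_\rho^N:\Phi^N_{\mathbf z}(c)\in E\}\le C(\vol E)^{1/2}
\]
for all $\mathbf z\in Z$ and all Borel sets $E\subset\C^{2k}$.
\end{prop}

\subsection{A lemma on transitivity}
The generation of Hamiltonian vector fields by shears, used below, is an idea from Anders\'en--Lempert theory and the study of infinitely transitive groups; see \cite{A,AKZ}.

\begin{lem}\label{dominant}
The map $\Phi^{8k}_{\mathbf z}$ has Zariski dense image.
\end{lem}

\begin{proof}
For $n\ge1$ let $Y_n\subset\C^{2k}$ be the Zariski closure of the image of $\Phi^n_{\mathbf z}$. Maps and vector fields on $\C^2$ will act diagonally on $\C^{2k}$. The variety $Y_n$ is irreducible and invariant under the vertical translations $(x,y)\mapsto(x,y+t)$, and $Y_{n+1}\supset h_n(Y_n)$. Also $\dim Y_1=1$. So it suffices to show that $\dim Y_{n+4}=\dim Y_n$ forces $\dim Y_n=2k$.

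Assume that these two dimensions agree. Then $Y_{j+1}=h_j(Y_j)$ for $n\le j<n+4$. Let $\mathfrak g$ be the space of polynomials on $\C^2$ whose Hamiltonian vector field preserves the ideal of $Y_{n+1}$. It contains the constants and is closed under the bracket $\{f,g\}=f_xg_y-f_yg_x$.

Write an orbit of $\h$ as $z_j=(x_{j-1},x_j)$, and use $(x,y)=(x_n,x_{n+1})$ as coordinates. The vertical field at time $j$ is, up to sign, the Hamiltonian field of $x_{j-1}$, and the $h_j$ have constant Jacobians. Taking $j=n,\dots,n+4$, we find that $\mathfrak g$ contains
\[
x_{n-1}=\frac{p_n(x)-y}{a_n},\quad x,\quad y,\quad x_{n+2}=p_{n+1}(y)-a_{n+1}x,\quad x_{n+3}=p_{n+2}(x_{n+2})-a_{n+2}y .
\]
Because $x,y\in\mathfrak g$, the space $\mathfrak g$ is stable under $\pa_x$ and $\pa_y$. Differentiating $p_n(x)$ and $p_{n+1}(y)$ gives $x^2,y^2\in\mathfrak g$, and their bracket gives $xy\in\mathfrak g$. The polynomial $x_{n+3}$ has degree $e=d_{n+1}d_{n+2}\ge4$, and $y^e$ is its only monomial of that degree. Applying $\pa_y^{e-3}$ gives $y^3\in\mathfrak g$.

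If $y^i\in\mathfrak g$, then repeated brackets with $x^2$ show that $\mathfrak g$ contains all monomials of degree $i$. In particular $xy^2\in\mathfrak g$. Since $\{xy^2,y^i\}=iy^{i+1}$, induction gives $\mathfrak g=\C[x,y]$.

Tuples of distinct points are Zariski dense in $Y_{n+1}$, so one of them is a smooth point. The gradient of a polynomial can be prescribed freely at $k$ distinct points. Hence the tangent space of $Y_{n+1}$ at this tuple is $\C^{2k}$.
\end{proof}

\subsection{Proof of Proposition \ref{kpoint}}

\begin{proof}
We take $N=8kL$, with $L$ to be chosen, and split $c$ into $L$ consecutive blocks of length $8k$. The tuple at the start of the $i$-th block depends only on $\mathbf z$ and the earlier blocks. It stays in a compact set of tuples of distinct points. Consider the derivative of the tuple at the end of the $i$-th block with respect to the variables of that block. Let $m_i(c)$ be the largest modulus of its $2k\times2k$ minors.

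\medskip\noindent
\emph{Step 1: All blocks are rarely degenerate together.}
We use the classical inequality
\[
\vol\{c\in\D_\rho^{8k}:|P(c)|<s\}\le C\Big(s\big/\sup_{\D_\rho^{8k}}|P|\Big)^\theta
\]
for non-zero polynomials $P$. Here $\theta>0$ depends only on $k$ and on a bound for the degree. It follows from the case of one variable by induction on the number of variables.

Fix the earlier blocks. By Lemma \ref{dominant}, applied to a shift of $\h$, one of the minors is a non-zero polynomial in the variables of the $i$-th block. By compactness, the largest supremum of a minor on $\D_\rho^{8k}$ is bounded below, uniformly in $\mathbf z\in Z$ and in the earlier blocks. So the values of the $i$-th block with $m_i<s$ have volume at most $Cs^\theta$, where $\theta=\theta(k,\Delta)$. Integrating from the last block to the first gives
\[
\vol\{c\in\D_\rho^N: m_i(c)<s\text{ for all }i\}\le Cs^{\theta L}.
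\]

\noindent
\emph{Step 2: One non-degenerate block is enough.}
Consider the set where a given minor of a given block has modulus at least $s$. Fix all variables except the $2k$ that belong to this minor. Then $\Phi^N_{\mathbf z}$ becomes a polynomial self-map $F$ of $\C^{2k}$ of bounded degree. The later blocks act by an automorphism whose Jacobian is a non-zero constant independent of $c$. So $|\det DF|\ge s/C$ on our set.

By B\'ezout's theorem, each point has a bounded number of preimages at which $\det DF\ne0$. The change of variables formula and Fubini's theorem show that the part of our set which is mapped into $E$ has volume at most $Cs^{-2}\vol E$.

\medskip
Summing over the blocks and the minors, the volume to be estimated is at most
\[
C\big(s^{\theta L}+s^{-2}\vol E\big)
\]
for every $s>0$. We may assume $0<\vol E\le1$. Take $L\ge2/\theta$ and $s=(\vol E)^{1/4}$.
\end{proof}

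\section{The support of the equilibrium measure}

We now combine Sections 3 and 4 to obtain Theorem \ref{finite}, and then deduce Theorem \ref{main}.

\subsection{Proof of Theorem \ref{finite}}

\begin{proof}
By \eqref{reverse}, after enlarging $\rho$, we may assume that $K^+_\h$ is thin. Let $\alpha$ be an exponent in Lemma \ref{basic}$(i)$ that works for all the sequences $\h+c$ with $\sup|c_n|\le\rho+1$, and for their shifts. Choose $k$ with
\begin{equation}\label{choice}
k\alpha^2\eta/2\ge A+4,
\end{equation}
and let $N=N(k,\Delta)$ be given by Proposition \ref{kpoint}.

For $c\in\D_{\rho+1}^N$ we write $G^+_c$, $\mu_c$, $J_c$ for the objects attached to $\h+c$. The current $\mu^-=\mu^-_\h$ and its support $J^-$ do not depend on $c$. Neither does the function $G=G^+_{S^N\h}$, and
\begin{equation}\label{tail}
G(z_N)=d_0\cdots d_{N-1}\,G^+_c(z).
\end{equation}

For a ball $U=B(\zeta,r)$, let
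\[
X_U=\{c\in\D_\rho^N:\ \mu_c(U)=0,\ \ J_c\cap B(\zeta,r/4)\ne\emptyset\}.
\]
The exceptional set of the theorem is the union of the $X_U$ over the balls with rational center and radius. Fix $U$. It is enough to show that the $\ep$-neighborhood $X_U^\ep$ of $X_U$ has volume $O(\ep^A)$. Below, $0<\ep<\min(1,r/4)$, and the constants do not depend on $\ep$ or $c$.

\medskip\noindent
\emph{Step 1: Measures that do not depend on $c$.}
Cover $J^-\cap\overline{B(\zeta,r/4)}$ by $O(\ep^{-4})$ open balls $B_i$ of radius $\ep$ with centers in this set. Let $\nu_i$ be the measure given by Proposition \ref{sweep} for $T=\mu^-$, $U$ and $B_i$. Fix $\de\in(0,r/2)$ with $k^2\log4/\log(2r/\de)\le1/2$. Let $Z$ be the compact set of $k$-tuples of points of $\pa U$ whose mutual distances are at least $\de$. By Proposition \ref{sweep}$(i)$,
\begin{equation}\label{half}
\nu_i^{\otimes k}(Z)\ge1/2\qquad\text{for all }i .
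\end{equation}

\noindent
\emph{Step 2: What an exceptional parameter forces.}
Let $c\in X_U$. Some $B_i$ contains a point of $J_c$, and $G^+_c$ vanishes there. Lemma \ref{basic}$(i)$ gives $\sup_{B_i}G^+_c\le C\ep^\alpha$. Since $dd^cG^+_c\wedge\mu^-=0$ on $U$, Proposition \ref{sweep}$(ii)$ gives
\[
\int G^+_c\,d\nu_i\le C\ep^\alpha .
\]
By Markov's inequality and \eqref{half}, the tuples $\mathbf z\in Z$ with $\sum_{j=1}^kG^+_c(z^j)\le4kC\ep^\alpha$ have $\nu_i^{\otimes k}$-measure at least $1/4$.

Take such a tuple and let $\|c'-c\|<\ep$. Replacing $c$ by $c'$ moves each point $z^j_N$ by $O(\ep)$, within a fixed ball $B'$. By \eqref{tail} and Lemma \ref{basic}$(i)$ applied to $G$, every entry of $\Phi^N_{\mathbf z}(c')$ lies in
\[
E_\ep=\{w\in B':G(w)\le C'\ep^{\alpha^2}\}.
\]
We have shown that for every $c'\in X_U^\ep$,
\begin{equation}\label{quarter}
\sum_i\nu_i^{\otimes k}\{\mathbf z\in Z:\Phi^N_{\mathbf z}(c')\in E_\ep^k\}\ge\frac14 .
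\end{equation}

\noindent
\emph{Step 3: Integration over the parameter.}
As $K^+_{S^N\h}$ is thin with exponent $\eta$, we have $\vol(E_\ep^k)=O(\ep^{k\alpha^2\eta})$. Integrate \eqref{quarter} in $c'$. The measures $\nu_i$ do not depend on $c'$, so Fubini's theorem and Proposition \ref{kpoint} give
\[
\vol X_U^\ep\le4\sum_i\int_Z\vol\{c'\in\D_{\rho+1}^N:\Phi^N_{\mathbf z}(c')\in E_\ep^k\}\,d\nu_i^{\otimes k}(\mathbf z)
=O\big(\ep^{-4+k\alpha^2\eta/2}\big).
\]
By \eqref{choice} this is $O(\ep^A)$.
\end{proof}

\subsection{A lemma on escape}
By Birkhoff's theorem, for $\vartheta$-almost every $\la$ the averages of $\log|\det DH_\la|$ along the forward and the backward $\si$-orbit of $\la$ exist and are equal. Call their common value $\tau(\la)$. The point of the next lemma is that it includes the case $\tau(\la)=0$.

\begin{lem}\label{escape}
Consider an absolutely continuous noise. For $\vartheta$-almost every $\la$ there is $\eta(\la)>0$ with the following property. If $\tau(\la)\ge0$, then $K^+_{\h(\la)+c}$ is almost surely thin with exponent $\eta(\la)$. If $\tau(\la)\le0$, the same holds for $K^-_{\h(\la)+c}$.
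\end{lem}

\begin{proof}
Reversing time gives a skew product over $\si^{-1}$ with an absolutely continuous noise, so it suffices to prove the first assertion. For $c\in\C^m$ let $H_{\la,c}$ be the perturbation of $H_\la$. Extend functions in $L^2(V)$ by zero, and define an operator on $L^2(V)$ by
\[
T_\la u(z)=\int u(H_{\la,c}(z))\,d\pi_\la(c),\qquad z\in V .
\]
We claim that $q(\la):=|\det DH_\la|\,\|T_\la\|<1$.

Let $\pi$ be an absolutely continuous probability measure on $\C$, and put
\[
P_\pi u(x,y)=\int u(x,y+t)\,d\pi(t).
\]
The operator $P_\pi:L^2(V)\to L^2(\C^2)$ has norm less than $1$. To see this, take Fourier transforms in $y$. If $v$ is supported in $\{|y|\le R\}$, then $\|\hat v\|_\infty\le CR\|v\|_2$. So at least half of $\|\hat v\|_2^2$ comes from outside a fixed small disc about $0$. Outside this disc $\sup|\hat\pi|<1$, and the bound follows from Plancherel's theorem.

Now condition on the first $m-1$ coordinates of $c$. The last coordinate has an absolutely continuous conditional law $\pi$, and it acts by a vertical translation. So $T_\la u$ is an average of functions $(P_\pi u)\circ F$, where $F$ is an automorphism with Jacobian $\det DH_\la$. Composition with $F$ divides $L^2$ norms by $|\det DH_\la|$. Thus $q(\la)$ is at most an average of numbers less than $1$, which proves the claim.

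The Birkhoff averages of the negative function $\max(\log q,-1)$ have a negative limit almost everywhere. Hence, for almost every $\la$ with $\tau(\la)\ge0$, there is $\gamma>0$ such that for every $\ell\ge0$,
\[
\prod_{j=\ell}^{n-1}\|T_{\si^j(\la)}\|=O(e^{-2\gamma n}).
\]
With the notation of Lemma \ref{basic}, independence gives
\[
\mathbb E\,(\vol E_{m\ell,mn})\le\big\langle T_{\si^\ell(\la)}\cdots T_{\si^{n-1}(\la)}\mathbf 1_V,\mathbf 1_V\big\rangle=O(e^{-2\gamma n}).
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely $\vol E_{m\ell,mn}=O(e^{-\gamma n})$ for every $\ell$. Lemma \ref{basic}$(ii)$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Fix $\la$ as in Lemma \ref{escape}, and suppose that $\tau(\la)\ge0$; the other case is symmetric. Choose $\rho$ larger than the bound for the noise. Let $I$ be given by Theorem \ref{finite} for $A=1$, the exponent $\eta(\la)$, and the common bounds of the sequences $\h(\la)+c$.

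Thinness does not depend on $(c_n)_{n\in I}$. So for almost every choice of $(c_n)_{n\notin I}$, Theorem \ref{finite} shows that $\supp\mu=J$ for Lebesgue almost every $(c_n)_{n\in I}$. The conditional law of $(c_n)_{n\in I}$ is absolutely continuous. The event $\supp\mu=J$ is Borel, since $J^\pm$ and $\supp\mu$ are lower semi-continuous in $c$. By Fubini's theorem it has probability one.

If the $H_\la$ preserve volume, then $\tau=0$, and both $K^+$ and $K^-$ are almost surely thin. They then have zero volume, so $K^\pm=J^\pm$ and $K=J$.
\end{proof}

\section{Random Fatou components}

In this section the noise is uniform of size $\rho$. Fix $\la$. Let $W_n=W_n(\la)$ be the closed set of points $w$ such that the forward orbit starting from $w$ at time $n$ is bounded for \emph{every} choice of $c_j\in\overline\D_\rho$, $j\ge n$. An orbit that lies in $W_n$ at time $n$ lies in $W_j$ at all later times $j$.

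Let $Q_n(w)$ be the set of positions at time $n+2$ that can be reached from $w$ at time $n$, with $c_n,c_{n+1}\in\D_\rho$. The map from $(c_n,c_{n+1})$ to this position is a triangular automorphism with Jacobian $1$. So $Q_n(w)$ is a connected open set of volume $\pi^2\rho^4$, in which the position is uniformly distributed. If $w\in W_n$, then $Q_n(w)\subset W_{n+2}$. If moreover $w\in V$, then $Q_n(w)\subset V$ by the filtration.

There is $\de>0$, independent of $\la$ and $n$, such that for all $w\in V$:
\begin{itemize}
\item[(a)] if $\|w'-w\|<\de$, then $Q_n(w')$ contains at least half of the volume of $Q_n(w)$;
\item[(b)] $Q_n(w)$ contains the ball of radius $\de$ about any position reached with $|c_n|,|c_{n+1}|<\rho/2$.
\end{itemize}

\subsection{Proof of Theorem \ref{fatou}}

\begin{proof}
\emph{Step 1: For almost every $\la$ and every $z$, almost surely either $z\notin K^+$ or $z_n\in W_n$ for all large $n$.}

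Let $u_\la(z)$ be the probability that $z\in K^+_{\h(\la)+c}$. This condition is closed in $(\la,z,c)$. Hence $u_\la(z)$ is upper semi-continuous, and it equals $1$ exactly on $W_0(\la)$. By compactness of $V$, every $\la$ belongs, for some $\ep>0$, to the set
\[
M_\ep=\{\la:\ \dist(w,W_0(\la))<\de\text{ for all }w\in V\text{ with }u_\la(w)\ge1-\ep\}.
\]
The complement of $M_\ep$ is the projection of a Borel set, so $M_\ep$ is $\vartheta$-measurable. By Poincar\'e recurrence, for almost every $\la$ there is $\ep$ such that $\si^n(\la)\in M_\ep$ for infinitely many $n\ge0$. Fix such a $\la$.

The conditional probability that $z\in K^+$, given $c_0,\dots,c_{mn-1}$, is $u_{\si^n(\la)}(z_{mn})$. By L\'evy's zero--one law it tends to $1$ almost surely on the event $z\in K^+$. On this event $z_{mn}\in V$ for large $n$. So $\dist(z_{mn},W_{mn})<\de$ for infinitely many $n$. At each of these times, by (a), the conditional probability that $z_j\in W_j$ for all large $j$ is at least $1/2$. A second application of L\'evy's law proves the claim.

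If $z_n\in W_n$, then $z_{n+2}$ lies in the open subset $Q_n(z_n)$ of $W_{n+2}$, and so $z\in\Int K^+$. Thus a given point almost surely lies outside $J^+$. Fubini's theorem gives $(i)$.

\medskip\noindent
\emph{Step 2: The number of components.}

Almost surely, Step 1 applies to all points with rational real and imaginary coordinates. Let $\Omega$ be a component of $\Int K^+$, let $\Omega_n$ be its image at time $n$, and take such a point $z\in\Omega$. For all large $n$ we have $z_n\in W_n\cap V$. Since $Q_n(z_n)$ is open and connected and contains $z_{n+2}$,
\begin{equation}\label{inside}
Q_n(z_n)\subset\Omega_{n+2}\cap W_{n+2}\cap V .
\end{equation}
Distinct components have disjoint images. So there are at most $\vol V/(\pi^2\rho^4)=(R/\rho)^4$ of them, which proves $(ii)$.

\medskip\noindent
\emph{Step 3: Contraction on $W_\ell\cap V$.}

Let $(w_n)_{n\ge\ell}$ be an orbit with $w_\ell\in W_\ell\cap V$. Then $w_n\in V$ for every choice of the noise. Apply Cauchy's inequality to each coordinate of $w_n$ along the discs $t\mapsto(c_j+te^{i\theta_j}(\rho-|c_j|))_j$, $|t|<1$, with suitable phases $\theta_j$. This gives
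\[
\sum_{j=\ell}^{n-1}(\rho-|c_j|)\Big\|\frac{\pa w_n}{\pa c_j}\Big\|\le2R .
\]
Let $L_{j,n}$ be the derivative of the map $w_j\mapsto w_n$ along the orbit. For $\ell<j<n$ its columns are $-a_j\,\pa w_n/\pa c_j$ and $\pa w_n/\pa c_{j-1}$. With $b_j=\rho-\max(|c_{j-1}|,|c_j|)$ we get
\[
\sum_{\ell<j<n}b_j\|L_{j,n}\|\le C .
\]
We turn this into exponential decay by a standard argument of Perron type. Put $A_n=\|L_{\ell,n}\|$ and $\Sigma_n=\sum_{\ell<j<n}b_j/A_j$. Since $A_n\le\|L_{j,n}\|A_j$, we have $A_n\Sigma_n\le C$. Therefore
\[
\Sigma_{n+1}=\Sigma_n+b_n/A_n\ge(1+b_n/C)\Sigma_n,\qquad \Sigma_{\ell+2}\ge b_{\ell+1}/C .
\]
By the ergodic theorem, $\prod_{j\le n}(1+b_j/C)$ almost surely grows exponentially. So almost surely, for every $\ell$, the norms $A_n\le C/\Sigma_n$ decay exponentially, uniformly in $w_\ell\in W_\ell\cap V$.

\medskip\noindent
\emph{Step 4: Each component is a basin.}

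Keep $\Omega$ and $z$ as in Step 2. The maps $z'\mapsto z'_n$ are locally uniformly bounded on $\Omega$, and so are their derivatives. By \eqref{inside} and Step 3, the derivatives decay exponentially on a non-empty open subset of $\Omega$. The logarithms of their norms are plurisubharmonic. By the two-constants theorem, the derivatives decay exponentially on every compact subset of $\Omega$. Hence so does $\|z'_n-z_n\|$.

Conversely, let $z'\in\C^2$ satisfy $\|z'_n-z_n\|\to0$. Almost surely $|c_n|,|c_{n+1}|<\rho/2$ for infinitely many $n$. By (b), $z'_{n+2}\in Q_n(z_n)$ for some large $n$, and \eqref{inside} gives $z'\in\Omega$. This proves $(iii)$ for the chosen $z$, and hence for every point of $\Omega$. It also shows that
\begin{equation}\label{trap}
\text{for every }z'\in\Int K^+\text{ there is }n\ge0\text{ with }z'_n\in\Int W_n .
\end{equation}

After time is reversed, the noise is uniform on discs of radii $\rho/|a_n|$. These radii are bounded above and below, and they are given by continuous functions on the base. The proof applies to them without change.
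\end{proof}

\section{Families without noise}

This section deduces Theorem \ref{generic} and Corollary \ref{long}. For a bounded sequence $\h$, let $e(\h)$ be the Hausdorff distance between $J_\h$ and $\supp\mu_\h$. The space $\overline\D_\rho^{\,\Z}$ carries the product topology.

\subsection{A continuity lemma}

\begin{lem}\label{cont}
Consider uniform noise of size $\rho$. For $\vartheta$-almost every $\la$ and almost every $c$, we have $e(\h(\la)+c')\to0$ as $c'\to c$ in $\overline\D_\rho^{\,\Z}$.
\end{lem}

\begin{proof}
Take $(\la,c)$ satisfying Theorem \ref{main}, and satisfying \eqref{trap} in both directions of time. We index the objects by the noise.

Let $z\notin J^+_c$. Then either $G^+_c(z)>0$, or $z_n\in\Int W_n$ for some $n$. The sets $W_n$ do not depend on the noise, so both conditions are open in $(z,c)$. Each of them excludes membership in $J^+$. The same holds for $J^-$. Since all the Julia sets lie in $V$, the set $J_{c'}$ lies in any prescribed neighborhood of $J_c$ when $c'$ is close to $c$.

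On the other hand $\mu_{c'}\to\mu_c$. So for $c'$ close to $c$, the compact set $J_c=\supp\mu_c$ lies in an arbitrarily small neighborhood of $\supp\mu_{c'}$. As $\supp\mu_{c'}\subset J_{c'}$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{generic}}
We imitate independent noise by a function on the base, using the random coloring device of Ab\'ert and Weiss \cite{AW}.

\begin{proof}
For $s>0$, let $O_s$ be the interior of the set of $b$ with $\vartheta\{\la:e(\h^b(\la))\ge s\}<s$. Every $b\in\bigcap_jO_{1/j}$ satisfies the conclusion, so it suffices to show that $O_s$ is dense. As $H$ can be replaced by any $H^b$, we need only find, for a given $\rho>0$, an element of $O_s$ with values in $\D_\rho^m$.

The $T$-window of a sequence $c$ is the list of its blocks with indices $|n|\le T$. Call a pair $(\la,w)$ \emph{good} if $e(\h(\la)+c')<s$ for every $c'\in\overline\D_\rho^{\,\Z}$ whose $T$-window is within $1/T$ of $w$ in each coordinate. This condition is measurable, since its complement is the projection of a Borel set. By Lemma \ref{cont}, we can fix $T$ so that $(\la,w)$ is good with probability greater than $1-s/4$, when $\la$ has law $\vartheta$ and $w$ is uniform and independent of $\la$.

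Since periodic points have measure zero, there is a finite Borel partition of $M$ with the following property: outside a set of $\la$ of measure less than $s/4$, the points $\si^n(\la)$, $|n|\le T$, lie in distinct cells. Give the cells independent uniform values in $\D_\rho^m$. This defines a random step function $b'$. For the $\la$ just described, the window $(b'(\si^n(\la)))_{|n|\le T}$ is uniformly distributed. By Fubini's theorem there is a choice of $b'$ for which $\la$ and its window form a good pair outside a set of measure less than $s/2$.

By Lusin's theorem there is a continuous function $b:M\to\D_\rho^m$ that equals $b'$ outside a set of measure less than $s/(4(2T+1))$. As $\vartheta$ is invariant, $\la$ and the window of $b$ form a good pair outside a set of measure less than $3s/4$. Every $b''$ close enough to $b$ has values in $\D_\rho^m$ and is within $1/T$ of $b$. So $e(\h^{b''}(\la))<s$ outside the same set, and $b\in O_s$.
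\end{proof}

\subsection{Proof of Corollary \ref{long}}

\begin{proof}
Let $M$ be a point, let $\h$ be the constant sequence $h$, and let $c$ be uniform noise of size $\rho$. Let $c^{(n)}$ be the sequence of period $n$ that agrees with $c$ at the indices $-\lfloor n/2\rfloor\le j<n-\lfloor n/2\rfloor$. The entries $c^{(n)}_0,\dots,c^{(n)}_{n-1}$ are independent and uniform. The sets $J$ and $J^*$ of the corresponding composition are the Julia set and the support of the equilibrium measure of $\h+c^{(n)}$. Since $c^{(n)}\to c$, Lemma \ref{cont} gives $e(\h+c^{(n)})\to0$ almost surely, and hence in probability.
\end{proof}

\end{document}
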